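# Quantum symmetric pair subalgebras as fixed points of categorified quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We realise the quantum symmetric pair subalgebra of any quasi-split Satake diagram of symmetrisable Kac–Moody type as a fixed-point object. It is the twisted Grothendieck ring of the categorified quantum group under the Chevalley involution, with the quantum parameter squared. In finite type we fold cyclotomic quiver Hecke algebras in the same way and obtain all finite dimensional irreducible modules with half-integral weights. Applications include bases of these modules labelled by fixed points of the Lusztig–Schützenberger involution, complete reducibility, a branching rule, and a new canonical basis of the coideal subalgebra.

## Introduction

A symmetric pair $(\mathfrak g,\mathfrak g^\theta)$ is defined by taking the fixed points of an involution. This description is lost in quantisation. The coideal subalgebras of Letzter [Le1] and Kolb [Ko] specialise to $U(\mathfrak g^\theta)$, but they are given by generators and not as invariants. They inherit no evident highest weight theory from the ambient quantum group.

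Their finite dimensional modules have therefore mostly been studied one family at a time. In type AI, Iorgov and Klimyk [IK] found, besides deformations of $\mathfrak{so}_n$-modules, a *nonclassical* series on which the generators have poles at $q=1$; see also [Wen]. Watanabe [Wat] treated modules with classical weights. Stroppel and Wang [SW] built a weight theory for $(\mathfrak{gl}_4,\mathfrak{gl}_2\times\mathfrak{gl}_2)$ and also met well-behaved modules whose weights do not specialise. Type AIII was then treated in all ranks in [Wa] and [HW]. The canonical bases of [BW] and the categorifications of [ES] and [BWW] are designed for classical integral weights.

We show that the fixed-point description returns after categorification, and that it governs the nonclassical series in all quasi-split types.

Let $\tau$ be an involution of a symmetrisable Dynkin diagram, possibly the identity. The Khovanov–Lauda–Rouquier 2-category $\dot{\mathcal U}$, which categorifies the quantum group at $q$, has an involution $\theta$ exchanging $\mathsf E_i$ and $\mathsf F_{\tau i}$. Its *twisted Grothendieck ring* $\mathbf K$ has a basis given by the $\theta$-fixed indecomposable 1-morphisms, and its structure constants are traces of $\theta$. Let $\dot U'$ be the idempotented quasi-split coideal subalgebra at the parameter $v=q^{-2}$, with generators $B_i$. Put
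$$\beta_{i,k}=\delta_{i,\tau i}\,\frac{q_i^{2k+1}+q_i^{-2k-1}}{q_i^{2}-q_i^{-2}},\qquad B_i^{(k)}=\frac1{[k]_{v_i}!}\prod_{j=0}^{k-1}(B_i-\beta_{i,j})\qquad(k\ge0).\tag{1}$$
Let ${}_{\mathcal A}\dot U'$ be the $\mathbb Z[q^{\pm1}]$-subalgebra generated by the $B_i^{(k)}1_\lambda$.

**Theorem 1** (Theorem 3.6, Corollary 4.4). *There is a ring isomorphism*
$${}_{\mathcal A}\dot U'\xrightarrow{\ \sim\ }\mathbf K,\qquad B_i^{(k)}1_\lambda\longmapsto[\mathsf F_i^{(k)}\mathsf E_{\tau i}^{(k)}1_\lambda].$$
*In particular, modulo $2$ the coideal subalgebra is the ring of $\theta$-invariants of Lusztig's integral form, divided by the ideal of norms $x+\theta(x)$.*

Now assume finite type. Call a finite dimensional unital $\dot U'$-module *half-integral* if each $B_i$ with $i=\tau i$ acts diagonalisably with eigenvalues among the $\beta_{i,k}$. In type AI these are nonclassical modules in the sense of [IK].

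If $\Lambda$ is dominant and $-\tau\Lambda=w_0\Lambda$, the crystal $\mathrm B(\Lambda)$ has a unique involution exchanging $\tilde e_i$ and $\tilde f_{\tau i}$. Let $X^+_\theta$ be the set of those $\Lambda$ for which it has a fixed vertex.

**Theorem 2** (Theorems 4.2, 4.5 and 4.6).

1. *For $\Lambda\in X_\theta^+$, the twisted Grothendieck group $L(\Lambda)$ of the cyclotomic quiver Hecke algebra is an irreducible $\dot U'$-module. It has a basis labelled by the fixed vertices of $\mathrm B(\Lambda)$.*
2. *The $L(\Lambda)$ are pairwise non-isomorphic, and every half-integral module is a direct sum of them.*
3. *The restriction of $L(\Lambda)$ to a Satake subdiagram is given by the stable components of the restricted crystal.*

Part 3 determines the eigenvalues of the $B_i$ with their multiplicities. In type ADE we also characterise the basis of $\mathbf K$ without categories (Theorem 5.1).

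The closest earlier work is that of Bodish, Elias and Rose [BER], who found the link between Chevalley-type folding and coideal subalgebras. Using a different symmetry of categorified $\mathfrak{gl}_m$, they verified relations of $U'_{-q^2}(\mathfrak{so}_m)$ in the twisted Grothendieck ring of a subquotient category. They identified that ring for $m=2$ and conjectured a description for all $m$. We do not address their conjecture, since our involution is not theirs.

Our proof of the isomorphism checks no relations. It computes traces on morphism spaces and recognises the result as the Letzter map of [Le2], [KY]. Folding by traces goes back to Lusztig [Lu], and a squared parameter appears for a similar reason in [LuV]. Our reduction modulo 2 follows the idea of Smith theory in [Tr].

In types AI and AIII the irreducible modules were classified in [IK] and [HW]. What is new there is their categorification and the resulting bases. Unlike [BWW], we use a twisted Grothendieck ring, so structure constants can be negative. We do not treat Satake diagrams with black nodes, or modules that are not half-integral.

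## 1. Preliminaries on quantum symmetric pairs

**Notation 1.1.** Put $\mathcal A=\mathbb Z[q^{\pm1}]$, $\mathbb K=\mathbb Q(q)$, $\mathbb F=\mathbb F_2(q)$ and $v=q^{-2}$. For an involution $\theta$ of a graded complex vector space $W$ let $\operatorname{tr}_q(W)=\sum_dq^d\operatorname{tr}(\theta\mid W_d)$. For an involution $\theta$ of an $\mathbb F_2$-vector space $N$ let $\widehat H(N)=\ker(1+\theta)/\operatorname{im}(1+\theta)$.

### 1.1. Quantum groups and coideal subalgebras

Fix a Cartan datum $(I,\cdot)$ and a root datum $(Y,X)$ with linearly independent simple roots $\alpha_i$ and linearly independent coroots $h_i$, as in [Lu]. Write $d_i=i\cdot i/2$, $a_{ij}=i\cdot j/d_i$, $q_i=q^{d_i}$, $v_i=v^{d_i}$ and $\lambda_i=\langle h_i,\lambda\rangle$.

Let $\tau$ be an involution of these data, and put $\theta=-\tau$ on $X$ and $Y$. A weight $\lambda\in X^\theta$ satisfies $\lambda_{\tau i}=-\lambda_i$. Put $\epsilon_i=-1$ if $i=\tau i$, and $\epsilon_i=1$ otherwise.

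Two quantum groups occur. The first is the idempotented algebra $\dot U_q$, with generators $\mathsf E_i,\mathsf F_i,1_\lambda$ and integral form ${}_{\mathcal A}\dot U_q$. The second is the $\mathbb K$-algebra $U_v$ at the parameter $v$, with generators $E_i,F_i,K_h$ and $K_i=K_{d_ih_i}$.

**Definition 1.2.** The *coideal subalgebra* $U'\subset U_v$ is generated by
$$B_i=F_i+\epsilon_i\,q_i^{a_{i,\tau i}}E_{\tau i}K_i^{-1}\quad(i\in I),\qquad K_h\quad(h\in Y^\theta).$$
Its idempotented form is $\dot U'=\bigoplus_{\lambda\in X^\theta}U'1_\lambda$, where $U'1_\lambda=U'/\sum_hU'(K_h-q^{-\langle h,\lambda\rangle})$.

Note that $B_i1_\lambda=1_{\lambda-\alpha_i+\alpha_{\tau i}}B_i$.

### 1.2. A shuffle model

For a sequence $\mathbf a=(a_1,\dots,a_n)$ in $I$ write $F_{\mathbf a}=F_{a_1}\cdots F_{a_n}$, and similarly $B_{\mathbf a}$. Let $\mathbf a\setminus k$ be the sequence with its $k$th entry removed.

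Let $\mathbb S$ be the space of finitely supported $\mathbb Q((q))$-valued functions on sequences, and let $\delta$ be the indicator function of the empty sequence. Define
$$(L_if)(\mathbf a)=\frac1{1-v_i^{-2}}\sum_{k:\,a_k=i}v^{\,i\cdot(a_1+\dots+a_{k-1})}f(\mathbf a\setminus k),\qquad(D_if)(\mathbf a)=f(i\,\mathbf a).$$
Lusztig's form [Lu, §1.2] embeds $U_v^-$ into $\mathbb S$ by $y\mapsto(\mathbf a\mapsto(F_{\mathbf a},y))$. Under this embedding $1$ becomes $\delta$, and left multiplication by $F_i$ becomes $L_i$. For $\mu\in X^\theta$ put
$$c_{i,\mu}=\epsilon_i\,q_i^{\,2\mu_i-2+a_{i,\tau i}}.$$

**Lemma 1.3** (Letzter map). *There is a linear isomorphism $\chi'\colon U'1_\lambda\to U_v^-$ with $\chi'(1_\lambda)=\delta$ and*
$$\chi'(B_iu)=(L_i+c_{i,\mu}D_{\tau i})\,\chi'(u)\qquad\text{for }u\in1_\mu\dot U'1_\lambda.$$

*Proof.* Put $\tilde E_i=E_iK_i^{-1}$. Then
$$\tilde E_iF_j-v^{i\cdot j}F_j\tilde E_i=\delta_{ij}\,v_i\frac{1-K_i^{-2}}{1-v_i^{-2}},\qquad D_iL_j-v^{i\cdot j}L_jD_i=\frac{\delta_{ij}}{1-v_i^{-2}}.$$
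The subalgebra generated by all $F_i,\tilde E_i,K_i^{-1}$ and the $K_h$ with $h\in Y^\theta$ contains $U'$ and has a triangular decomposition. Since $Y^\theta\cap\sum\mathbb Z_{\geq0}h_i=0$, its Borel part has a character killing all $\tilde E_i,K_i^{-1}$ and sending $K_h$ to $q^{-\langle h,\lambda\rangle}$.

The induced module is $U_v^-$, with $F_i$ acting as $L_i$ and $\tilde E_i$ as $v_iD_i$. On vectors of weight $\mu$, the element $K_{\tau i}K_i^{-1}$ acts by $q_i^{2\mu_i}$. Acting on $\delta$ therefore defines $\chi'$ with the stated recursion. In particular $\chi'(B_{\mathbf a}1_\lambda)$ equals $F_{\mathbf a}$ plus terms of smaller height.

If some $F_{\mathbf a}$ form a basis of $U_v^-$, the corresponding $B_{\mathbf a}1_\lambda$ form a basis of $U'1_\lambda$ by [Ko, Prop. 6.2]. Hence $\chi'$ is bijective. ∎

## 2. The categorified Chevalley involution

### 2.1. The 2-category

Let $\mathcal U$ be the 2-category of [KL3] over $\mathbb C$, and $\dot{\mathcal U}$ its idempotent completion. A *word* is a product of letters $\mathsf E_i,\mathsf F_i$. We write $\operatorname{HOM}$ for graded spaces of 2-morphisms and $\otimes$ for their horizontal composition. We use the following facts from [KL3, §3].

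- **(U1)** Diagrams are invariant under planar isotopy. A dot has degree $i\cdot i$. A crossing of equally oriented strands has degree $-i\cdot j$, and a sideways crossing has degree $0$. The cup and cap between $1_\nu$ and $\mathsf F_i\mathsf E_i1_\nu$ have degree $d_i(1+\nu_i)$. Those for $\mathsf E_i\mathsf F_i1_\nu$ have degree $d_i(1-\nu_i)$.
- **(U2)** The two sideways crossings between $\mathsf E_j\mathsf F_i1_\nu$ and $\mathsf F_i\mathsf E_j1_\nu$ are mutually inverse if $i\ne j$. If $i=j$, both composites are $-\mathrm{id}$ plus terms factoring through $1_\nu$. These terms are absent if $\nu_i=0$.
- **(U3)** A dot slides through a sideways crossing, up to a multiple of a cap followed by a cup. A strand slides across a crossing of two strands of the other orientation, up to terms factoring through a word with one letter.
- **(U4)** If $\nu_i=0$, the cup $1_\nu\to\mathsf E_i\mathsf F_i1_\nu$ followed by the sideways crossing is $\eta$ times the opposite cup. The sign $\eta$ does not depend on $i$ or $\nu$.

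A diagram without closed components is *minimal* if no strand meets itself and any two strands meet at most once. Webster's nondegeneracy theorem [We3, Thm. A] gives:

- **(U5)** For two words, choose a minimal diagram for each matching of their endpoints and a position for dots on each strand. The resulting dotted diagrams form a basis of $\operatorname{HOM}$ over the polynomial ring of bubbles in the rightmost region. Moreover $K_0(\dot{\mathcal U})={}_{\mathcal A}\dot U_q$.

**Definition 2.1.** Let $\theta$ reverse all orientations, relabel strands by $\tau$ and regions by $\theta$, and multiply each crossing of equally labelled strands by $-1$.

This is the symmetry $\tilde\omega$ of [KL3, §3.3] composed with a relabelling. It is a strict involution, and it preserves degrees and both compositions.

### 2.2. Twisted Grothendieck groups

Let $\mathcal C$ be a graded Krull–Schmidt category over $\mathbb C$. Let $\theta$ be an autoequivalence with an isomorphism $\gamma\colon\theta^2\to\mathrm{id}$ such that $\theta\gamma=\gamma\theta$. An *equivariant object* is an object $M$ with an isomorphism $\phi_M\colon\theta M\to M$ satisfying $\phi_M\theta(\phi_M)=\gamma_M$. For two such objects, $f\mapsto\theta\cdot f=\phi_N\theta(f)\phi_M^{-1}$ is an involution of $\operatorname{HOM}(M,N)$.

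The group $K^\theta(\mathcal C)$ is the split Grothendieck group of equivariant objects modulo the relations $[M,-\phi]=-[M,\phi]$ and $[N\oplus\theta N,\text{swap}]=0$; see [Lu, §11.1] and [BER].

It is a free $\mathcal A$-module on the fixed indecomposables $P\cong\theta P$, taken up to shift, each with one of its two equivariant structures. The coefficient of $[P]$ in $[M]$ is the graded trace of $\theta$ on the multiplicity space of $P$ in $M$. The trace of an involution is congruent to the dimension modulo 2. Forgetting $\phi$ therefore gives
$$\mathbb F_2\otimes K^\theta(\mathcal C)\cong\widehat H\big(\mathbb F_2\otimes K_0(\mathcal C)\big).\tag{2}$$
This isomorphism is compatible with products and module structures.

### 2.3. The folded generators

Define the ring
$$\mathbf K=\bigoplus_{\mu,\lambda\in X^\theta}K^\theta(1_\mu\dot{\mathcal U}1_\lambda).$$
Let $\sigma\colon\mathsf E_j\mathsf F_i\to\mathsf F_i\mathsf E_j$ be the sideways crossing, multiplied by $\eta$ if $i=j$. For $\lambda\in X^\theta$ put $\mathsf X_i1_\lambda=\mathsf F_i\mathsf E_{\tau i}1_\lambda$.

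If $i=\tau i$ then $\lambda_i=0$. So (U2) shows in all cases that $\sigma$ is an equivariant structure on $\mathsf X_i1_\lambda$. The products $\mathsf X_{\mathbf a}1_\lambda$ are then equivariant too.

## 3. The folding theorem

Throughout this section $\lambda\in X^\theta$ is fixed and all words end in $1_\lambda$.

### 3.1. Fixed indecomposables

Let $J_m$ be the ideal, for vertical composition, generated by the identities of words of length less than $m$ and by bubbles of positive degree in the rightmost region. It is $\theta$-stable. For a word $Y$ of length $m$ put
$$\overline H(Y,M)=\operatorname{HOM}(Y,M)/J_m.$$
The next lemma is a form of the triangular basis of $\mathcal U$, cf. [Br].

**Lemma 3.1.** *Let $M$ be a word. For any choices in (U5), the dotted minimal diagrams in which no strand joins two points of $Y$ form a basis of $\overline H(Y,M)$.*

*Proof.* The *width* of a diagram is the least number of intersections with a generic path from its leftmost to its rightmost region. By isotopy, $J_m$ is spanned by diagrams of width less than $m$ and by multiples of positive degree bubbles.

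The diagrams in the statement have width $m$. For each remaining matching choose a minimal diagram with all caps below all cups. It has width less than $m$. So it suffices to show that rewriting a diagram in the basis (U5) never increases the width.

The rewriting in [KL3, Prop. 3.11] uses five moves: sliding a dot through a crossing, sliding a bubble across a strand, removing a curl, removing a double crossing, and moving a strand across a crossing. Each changes the diagram only inside a small disc. In each of the five local pictures, a path through the disc meets at least as many strands as the shorter way around its boundary. A path realising the width can therefore be chosen outside the disc, and it remains available in every resulting term. ∎

Let $\overline{\mathcal U}_m$ be the category of words of length $m$ with morphism spaces $\overline H$. By (U2), each $\sigma$ becomes invertible there, and $\theta$ sends it to the inverse of another $\sigma$. We call composites of the $\sigma^{\pm1}$ *canonical*.

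Each word has a unique canonical isomorphism to a word $\mathsf F_{\mathbf a}\theta(\mathsf F_{\mathbf b})$, because two ways of sorting it differ only by the interchange law. Let $R(\alpha)$ be the quiver Hecke algebra, realised by downward diagrams.

**Lemma 3.2** (Top layer). *The rule $r\boxtimes r'\mapsto r\otimes\theta(r')$ and the canonical isomorphisms identify $\overline{\mathcal U}_m$, up to equivalence, with*
$$\bigoplus_{\operatorname{ht}\alpha+\operatorname{ht}\beta=m}R(\alpha)\boxtimes R(\beta).$$
*Under this identification $\theta$ exchanges the two factors.*

*Proof.* By Lemma 3.1 the rule sends a basis to a basis. The involution $\theta$ preserves canonical isomorphisms. By (U3) these commute with dots and with crossings of equally oriented strands. So they identify $\theta(r\otimes\theta(r'))=\theta(r)\otimes r'$ with $r'\otimes\theta(r)$. ∎

Let $\mathbf B$ be the set of self-dual indecomposable graded projective modules over the $R(\alpha)$. By [KL1] it is a basis of the integral form of $U_v^-$, where we let the grading shift act as $v^{-1}=q^2$. Graded dimensions of $\operatorname{HOM}$ spaces give Lusztig's form.

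**Corollary 3.3.** *Up to shift, the fixed indecomposables of $\dot{\mathcal U}1_\lambda$ are objects $P_b$ labelled by $b\in\mathbf B$. The shortest word containing a shift of $P_b$ has length $2\operatorname{ht}b$, and the image of $P_b$ in the corresponding top layer is $b\boxtimes b$.*

*Proof.* Positive degree bubbles lie in the radical. So the identity of an indecomposable lies in $J_m$ exactly when it occurs in a word of length less than $m$. The indecomposables first occurring in length $m$ thus correspond to those in the idempotent completion of $\overline{\mathcal U}_m$. By Lemma 3.2 these are the $b\boxtimes b'$, and $\theta$ exchanges $b$ and $b'$. ∎

### 3.2. Twisted characters

For an equivariant $M\in\dot{\mathcal U}1_\lambda$ define $\chi(M)\in\mathbb S$ by
$$\chi(M)(\mathbf a)=\operatorname{tr}_q\overline H(\mathsf X_{\mathbf a}1_\lambda,M).$$
This gives a linear map $\chi\colon\mathbb K\otimes\mathbf K1_\lambda\to\mathbb S$ with $\chi(1_\lambda)=\delta$.

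**Lemma 3.4** (Expansion). *We have $\chi(M)=\sum_b\operatorname{tr}_q(H_b)\,b$, where $H_b$ is a graded quotient of $\operatorname{HOM}(P_b,M)$. For one of the two equivariant structures, $\chi(P_b)$ equals $b$ plus terms of smaller height.*

*Proof.* If $M$ is a word, draw each basis diagram of Lemma 3.1 as a morphism of $\overline{\mathcal U}_m$ followed by a diagram which only creates dotted cups. This shows that $\overline H(-,M)$ is a projective $\overline{\mathcal U}_m$-module, and the same follows for every $M$.

Write this module as $\bigoplus H_{b,b'}\otimes(b\boxtimes b')$ by splitting its head equivariantly. Only the terms $H_b=H_{b,b}$ contribute to the trace. The flip on $W\otimes W$ has graded trace $\sum_dq^{2d}\dim W_d$, so $b\boxtimes b$ contributes $(F_{\mathbf a},b)$ at $\mathbf a$. The last claim follows from Corollary 3.3. ∎

We use this equivariant structure on $P_b$ from now on. The main step is the following recursion, proved in Section 6.

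**Proposition 3.5** (Trace recursion). *For an equivariant $M\in1_\mu\dot{\mathcal U}1_\lambda$,*
$$\chi(\mathsf X_iM)=(L_i-\beta_{i,0}+c_{i,\mu}D_{\tau i})\,\chi(M).$$

**Theorem 3.6** (Folding). *The assignment $B_i1_\lambda\mapsto[\mathsf X_i1_\lambda]+\beta_{i,0}1_\lambda$ defines an algebra isomorphism $\dot U'\to\mathbb K\otimes\mathbf K$. It identifies $\chi'$ with $\chi$.*

*Proof.* Put $\mathsf B_i=[\mathsf X_i]+\beta_{i,0}$. By Lemma 1.3 and Proposition 3.5,
$$\chi(\mathsf B_{\mathbf a}1_\lambda)=\chi'(B_{\mathbf a}1_\lambda)\qquad\text{for all }\mathbf a.$$
Let $\mathbf K_n$ be the $\mathbb K$-span of the $[P_b]$ with $\operatorname{ht}b\le n$. By Corollary 3.3 it has the same dimension as the part $U^-_{\le n}$ of $U_v^-$ of height at most $n$. It contains the $\mathsf B_{\mathbf a}1_\lambda$ of length at most $n$, and their images under $\chi$ span $U^-_{\le n}$.

Hence $\chi\colon\mathbf K_n\to U^-_{\le n}$ is bijective for all $n$. So $\chi^{-1}\chi'$ is a linear isomorphism sending $B_{\mathbf a}1_\lambda$ to $\mathsf B_{\mathbf a}1_\lambda$ for all $\mathbf a$ and $\lambda$. It is therefore multiplicative. ∎

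## 4. Finite dimensional irreducible modules

Except in §4.2, the Cartan datum is now of finite type. For a dominant weight $\Lambda$ put $\Lambda^\diamond=\theta w_0\Lambda$, and let $V(\Lambda)$ be the irreducible $\dot U_q$-module.

### 4.1. Folding cyclotomic quotients

Let $\mathcal L(\Lambda)$ be the quotient of $\dot{\mathcal U}1_\Lambda$ by the left ideal generated by all $\mathsf E_i1_\Lambda$ and all positive degree bubbles. By [KK] and [We1, Ch. 3] it is the category of graded projective modules over the cyclotomic quiver Hecke algebra. Its Grothendieck group is the integral form of $V(\Lambda)$, and $\operatorname{HOM}$ categorifies the Shapovalov form.

In particular its highest and lowest weight objects $v_\pm$ have graded endomorphism ring $\mathbb C$. Its indecomposables form the crystal $\mathrm B(\Lambda)$, with operators induced by $\mathsf E_i$ and $\mathsf F_i$ [LV].

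**Lemma 4.1.** *If $\Lambda=\Lambda^\diamond$, there is a functor $\theta$ on $\mathcal L(\Lambda)$ with $\theta(xM)=\theta(x)\theta(M)$, and an isomorphism $\gamma\colon\theta^2\to\mathrm{id}$ with $\gamma_{xM}=x\gamma_M$. If some indecomposable is fixed, then $\theta\gamma=\gamma\theta$.*

*Proof.* The functor $x1_\Lambda\mapsto\theta(x)v_-$ kills the defining ideal, so it descends to $\mathcal L(\Lambda)$. On $V(\Lambda)$ it induces the map of [Lu, 21.1.2] twisted by $\tau$. This map permutes the canonical basis and exchanges the highest and lowest weight vectors. Hence $\theta^2v_+\cong v_+$, and any such isomorphism extends to $\gamma$.

Both $\theta\gamma$ and $\gamma\theta$ are determined by their values on $v_+$. So $\theta\gamma=\kappa\,\gamma\theta$ for a scalar $\kappa$.

Let $\phi\colon\theta P\to P$ be an isomorphism with $P$ indecomposable, and put $u=\phi\,\theta(\phi)\gamma_P^{-1}$. Naturality of $\gamma$ gives $\phi\,\theta(u)\phi^{-1}=\kappa^{-1}u$. An automorphism of the local algebra $\operatorname{End}(P)$ is trivial modulo the radical, so $\kappa=1$. ∎

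On $\mathrm B(\Lambda)$ the functor $\theta$ exchanges $\tilde e_i$ and $\tilde f_{\tau i}$. As the crystal is connected, it is the involution of the introduction and agrees with the permutation of the canonical basis.

For $\Lambda\in X_\theta^+$ put $L_{\mathcal A}(\Lambda)=K^\theta(\mathcal L(\Lambda))$ and $L(\Lambda)=\mathbb K\otimes L_{\mathcal A}(\Lambda)$. This is a $\dot U'$-module by Theorem 3.6. It has a basis labelled by the fixed vertices.

**Theorem 4.2** (Irreducibility). *The modules $L(\Lambda)$, $\Lambda\in X_\theta^+$, are absolutely irreducible and pairwise non-isomorphic.*

*Proof.* Let $\pi$ be a finite $\diamond$-stable set of dominant weights which is closed downwards in the dominance order. Call an indecomposable 1-morphism *negligible* if it occurs in a word passing through a weight outside $W\pi$.

Let $S$ and $S'$ be the quotients of ${}_{\mathcal A}\dot U_q$ and $\mathbf K$ by the spans of the negligible basis elements. These are $\mathcal A$-free algebras. For $\Lambda\in\pi$, the first acts on $K_0(\mathcal L(\Lambda))$ and the second on $L_{\mathcal A}(\Lambda)$, when the latter is defined.

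The quotient of $\dot U_q$ by the $1_\mu$ with $\mu\notin W\pi$ is $\prod_{\Lambda\in\pi}\operatorname{End}V(\Lambda)$, see [Lu, §29.2]. Hence $S$ has rank at most $\sum_{\Lambda\in\pi}(\dim V(\Lambda))^2$.

The contravariant form on $V(\Lambda)$ has Gram matrix congruent to the identity modulo $q$ in the canonical basis. It therefore stays nondegenerate on the reduction $V_{\mathbb F}(\Lambda)$. So the $V_{\mathbb F}(\Lambda)$ are absolutely irreducible, and they have distinct highest weights. The density theorem and the rank bound give
$$\mathbb F\otimes S\cong\prod_{\Lambda\in\pi}\operatorname{End}V_{\mathbb F}(\Lambda).$$

Here $\theta$ permutes the factors by $\diamond$ and acts on the stable factors by conjugation. For a vector space $N$ with involution in characteristic 2 we have $\widehat H(\operatorname{End}N)=\operatorname{End}\widehat H(N)$, since $N$ is a sum of a trivial and a free module. Applying $\widehat H$ and (2) shows that the action map
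$$S'\longrightarrow\prod_{\Lambda\in\pi\cap X_\theta^+}\operatorname{End}_{\mathcal A}L_{\mathcal A}(\Lambda)\tag{3}$$
becomes bijective over $\mathbb F$.

Both sides are free of finite rank. So (3) is bijective over the localisation $\mathcal A_{(2)}$, and hence over $\mathbb K$. Since $\pi$ can be arbitrarily large, the theorem follows. ∎

### 4.2. Divided powers

In this subsection the Cartan datum is arbitrary. Put $\mathsf X_i^{(k)}=\mathsf F_i^{(k)}\mathsf E_{\tau i}^{(k)}$.

**Proposition 4.3.** *For a suitable equivariant structure, $[\mathsf X_i^{(k)}1_\lambda]=B_i^{(k)}1_\lambda$.*

*Proof.* If $i\ne\tau i$, then $\mathsf X_i^k$ is a sum of shifts of the indecomposable $\mathsf X_i^{(k)}$. Comparing leading terms by Lemma 3.4 gives the claim.

If $i=\tau i$, the 2-functor from the $\mathfrak{sl}_2$ category commutes with $\theta$ and replaces $q$ by $q_i$. So it suffices to treat $\mathfrak{sl}_2$.

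There the $\mathsf X^{(k)}$ are indecomposable, and $\mathsf X\mathsf X^{(k)}$ is a sum of shifts of $\mathsf X^{(k)}$ and $\mathsf X^{(k+1)}$ [La]. With Lemma 3.4 this gives
$$[\mathsf X^{(k)}]=\frac1{[k]_v!}\prod_{j<k}(B-\xi_j)$$
for certain $\xi_j\in\mathbb K$, with $\xi_0=\beta_0$.

To find the $\xi_j$, consider $L(n\rho)$ for $\mathfrak{sl}_3$ with $\tau=\mathrm{id}$. The zero weight space of $V(n\rho)$ has dimension $n+1$. On it, $\mathsf F_1\mathsf E_1$ has the eigenvalues $[j]_q[j+1]_q$ for $0\le j\le n$, and these stay distinct in $\mathbb F$. The involution $\theta$ commutes with this operator. Over $\mathbb F$ it is thus diagonalisable, and hence trivial.

By (2), $L(n\rho)$ has dimension $n+1$ and $B_1$ has simple spectrum on it. Since $\mathsf X_1^{(n+1)}$ acts by zero, this spectrum is $\{\xi_0,\dots,\xi_n\}$.

For our parameters the Serre relation of [Ko, §7] reads
$$B_1^2B_2-[2]_vB_1B_2B_1+B_2B_1^2=-B_2.$$
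Write eigenvalues of $B_1$ as $(z+z^{-1})/(q^2-q^{-2})$. The relation says that $B_2$ can connect the eigenvalue for $z$ only to those for $q^{\pm2}z$. By Theorem 4.2 all eigenvalues are connected, and $\xi_0$ corresponds to $z=q$. Hence $\{\xi_0,\dots,\xi_n\}=\{\beta_0,\dots,\beta_n\}$ for every $n$, and so $\xi_n=\beta_n$. ∎

**Corollary 4.4** (Integral form). *Theorem 3.6 identifies ${}_{\mathcal A}\dot U'$ with $\mathbf K$. Consequently*
$$\mathbb F_2\otimes{}_{\mathcal A}\dot U'\cong\widehat H(\mathbb F_2\otimes{}_{\mathcal A}\dot U_q).$$

*Proof.* Proposition 4.3 gives ${}_{\mathcal A}\dot U'\subset\mathbf K$. Each $b\in\mathbf B$ is a $\mathbb Z[v^{\pm1}]$-combination of monomials in the $F_i^{(k)}$. By Lemma 3.4, the same combination of monomials in the $B_i^{(k)}$ differs from $[P_b]$ by an $\mathcal A$-combination of $[P_{b'}]$ of smaller height. Induction gives equality. The second claim is (2). ∎

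For example, in rank one the decomposition $\mathsf X^2\cong(q+q^{-1})^2\,\mathsf X^{(2)}\oplus(q+q^{-1})\,\mathsf X$ folds to
$$[\mathsf X]^2=(q^2+q^{-2})[\mathsf X^{(2)}]+(q-q^{-1})[\mathsf X].$$

### 4.3. Classification

If $i\ne\tau i$, then $B_i$ shifts weights and is nilpotent on finite dimensional unital modules. Such a module is therefore half-integral exactly when all $B_i^{(k)}$ act by zero for large $k$. By Proposition 4.3 this holds for $L(\Lambda)$.

**Theorem 4.5** (Complete reducibility). *Every half-integral module is a direct sum of modules $L(\Lambda)$.*

*Proof.* Given $\lambda\in X^\theta$, choose large integers $\nu_i$ with $\lambda_i=\nu_{\tau i}-\nu_i$, and put
$$Q=1_\lambda\dot U'\Big/\sum_i1_\lambda B_i^{(\nu_i+1)}\dot U'.$$
The dual of a half-integral module is a quotient of a sum of such right modules. It suffices to show that $Q$ is a sum of modules $L(\Lambda)^*$.

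*An upper bound.* Let $N=U_q^-/\sum_i\mathsf F_i^{\nu_i+1}U_q^-$. Its dimension $d$ is that of the irreducible module with highest weight $(\nu_i)$. Filter $Q$ by the length of monomials. By Lemma 1.3 the relations of $U_v^-$ hold in the associated graded space, so $\dim Q\le d$.

*The unfolded module.* Consider
$$\tilde Q=1_\lambda\dot U_q\Big/\sum_i\big(1_\lambda\mathsf F_i^{(\nu_i+1)}\dot U_q+1_\lambda\mathsf E_{\tau i}^{(\nu_i+1)}\dot U_q\big).$$
By the right-handed version of [Lu, 23.3.8], it has dimension $d^2$. Its associated graded space is thus $N\otimes N$, with $y\otimes y'$ corresponding to $1_\lambda y\,\theta(y')$. The involution $\theta$ acts there by the flip, so it has trace $d$ on $\tilde Q$.

Let $\Sigma_\Lambda$ be the set of indecomposables of weight $\lambda$ in $\mathcal L(\Lambda)$ that occur in no object $\mathsf F_i^{(\nu_i+1)}M$ or $\mathsf E_{\tau i}^{(\nu_i+1)}M$. By the dual form of [CR, Prop. 5.20], the images of $\mathsf F_i^k$ and $\mathsf E_i^k$ on $V(\Lambda)$ are spanned by the indecomposables occurring in the images of these functors. Hence $\Sigma_\Lambda$ is a basis of $\tilde Q\otimes_{\dot U_q}V(\Lambda)$.

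Take the trace of $\theta$ on the decomposition
$$\tilde Q=\bigoplus_\Lambda\big(\tilde Q\otimes_{\dot U_q}V(\Lambda)\big)\otimes V(\Lambda)^*.$$
This gives
$$d=\sum_{\Lambda\in X^+_\theta}|\Sigma_\Lambda^\theta|\,\dim L(\Lambda).\tag{4}$$

*A lower bound.* By Proposition 4.3, no element of $\Sigma_\Lambda^\theta$ occurs in a vector of $B_i^{(\nu_i+1)}L(\Lambda)$. Therefore $\dim Q\otimes_{\dot U'}L(\Lambda)\ge|\Sigma_\Lambda^\theta|$. By Theorem 4.2 the natural map
$$Q\longrightarrow\bigoplus_\Lambda\big(Q\otimes_{\dot U'}L(\Lambda)\big)\otimes L(\Lambda)^*$$
is surjective. By (4) its target has dimension at least $d\ge\dim Q$, so it is an isomorphism. ∎

### 4.4. Branching and weights

Let $J\subset I$ be $\tau$-stable. Keeping the lattices $X$ and $Y$, we obtain a subalgebra $\dot U'_J$ with irreducible modules $L_J(\Xi)$.

**Theorem 4.6** (Branching rule). *The multiplicity of $L_J(\Xi)$ in $L(\Lambda)$ is the number of $\theta$-stable components of highest weight $\Xi$ in the $J$-crystal $\mathrm B(\Lambda)$.*

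*Proof.* Apply the proof of Theorem 4.2 to $J$, with $\pi$ large. By (3) the central idempotent for $\Xi$ is defined over $\mathcal A_{(2)}$. Modulo 2 it is the class of the central idempotent for $\Xi$ in $\mathbb F\otimes S$. So the $\Xi$-isotypical part of $L(\Lambda)$ has the dimension of $\widehat H(N)$, where $N$ is the $\Xi$-isotypical part of $V_{\mathbb F}(\Lambda)$.

By [Lu, 27.1.8], $N$ is equivariantly isomorphic to a subquotient of $V_{\mathbb F}(\Lambda)$ with basis the canonical basis elements in the components of highest weight $\Xi$. Hence $\dim\widehat H(N)$ is the number of fixed vertices in these components. Each stable component contains $\dim L_J(\Xi)$ of them, and the others contain none. ∎

**Corollary 4.7** (Weights). *Let $i=\tau i$. The multiplicity of the eigenvalue $\beta_{i,k}$ of $B_i$ on $1_\lambda L(\Lambda)$ is the number of fixed vertices of weight $\lambda$ with $\varepsilon_i=k$.*

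*Proof.* Take $J=\{i\}$. The module $L_J(\lambda+k\alpha_i)$ is one dimensional and is killed by $B_i^{(k+1)}$. These modules are pairwise non-isomorphic, so by induction on $k$ the element $B_i$ acts by $\beta_{i,k}$. Now apply Theorem 4.6. ∎

**Remark 4.8.** If $\theta=w_0$, Stembridge's count of fixed points [St] gives
$$\dim L(\Lambda)=\lim_{t\to-1}\ \prod_{\alpha>0}\frac{1-t^{\langle\alpha^\vee,\Lambda+\rho\rangle}}{1-t^{\langle\alpha^\vee,\rho\rangle}}.$$
His “$q=-1$ phenomenon” thus computes the dimension of an irreducible module.

**Example 4.9.** Take $\mathfrak{gl}_4$ with $\tau\neq\mathrm{id}$. After adjoining $\iota=\sqrt{-1}$ and rescaling the middle generator, $U'$ is the algebra of [SW] at the parameter $v$.

For a partition $\Lambda$, our basis is labelled by the self-evacuating semistandard tableaux of shape $\Lambda$ with entries at most 4. In the notation of [SW], the eigenvalues of $B_0$ are $[\iota v^{k+1/2};0]$. These are among the good weights that do not specialise.

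**Example 4.10.** Take split type $E_8$ and let $\Lambda$ be the highest root. The fixed vertices are the eight vertices of weight zero. So $L(\Lambda)$ is irreducible of dimension 8, smaller than any nontrivial $\mathfrak{so}_{16}$-module. Each $B_i$ has the eigenvalue $\beta_{i,1}$ once and $\beta_{i,0}$ seven times.

## 5. Canonical bases

Let $\psi$ reflect diagrams in the horizontal axis and reverse their orientations [KL3, §3.3]. It fixes words, inverts grading shifts and commutes with $\theta$. Thus $(M,\phi)\mapsto(\psi M,\psi(\phi)^{-1})$ induces a ring involution of $\mathbf K$. By (U2) it sends $[\mathsf X_i]$ to $\epsilon_i[\mathsf X_i]$. On $\dot U'$ it is therefore given by
$$\bar q=q^{-1},\qquad\overline{1_\lambda}=1_\lambda,\qquad\overline{B_i}=\epsilon_iB_i.$$
In type ADE, the set $\mathbf B$ is the canonical basis of $U_v^-$ [VV].

**Theorem 5.1** (Canonical basis). *In finite type ADE, $[P_b]$ is the unique element $C\in{}_{\mathcal A}\dot U'1_\lambda$ with*
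$$\overline C=\pm C,\qquad\chi'(C)\in b+\sum_{b'\in\mathbf B}q\mathbb Z[[q]]\,b'.$$
*These elements correspond to the $\theta$-fixed canonical basis elements of $\dot U_q$. Coefficient by coefficient, their structure constants are congruent modulo $2$ to Lusztig's, and are bounded by them in absolute value.*

*Proof.* Corollary 3.3 gives $\psi P_b\cong P_b$, so $\overline{[P_b]}=\pm[P_b]$. By [We2, Thm. A] the self-dual indecomposables give the canonical basis of $\dot U_q$, which is almost orthonormal. Hence $\operatorname{HOM}(P_{b'},P_b)$ lies in positive degrees for $b'\ne b$. Lemma 3.4 now gives the second condition.

Conversely, let $C=\sum c_{b'}[P_{b'}]$ satisfy both conditions. Unitriangularity gives $c_{b'}\in\delta_{b,b'}+q\mathbb Z[q]$, and the first condition gives $\overline{c_{b'}}=\pm c_{b'}$. So $c_{b'}=\delta_{b,b'}$.

The two sets of structure constants are traces of an involution and dimensions on the same multiplicity spaces. This gives the last claim. ∎

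## 6. Calculation of the traces in Proposition 3.5

Let $Y=\mathsf X_{\mathbf a}1_\lambda$ have length $m$, and put $V=\overline H(Y,\mathsf X_iM)$. We construct a $\theta$-stable filtration $V_0\subset V'\subset V$ whose layers give the three terms of the recursion.

All subspaces and maps below are natural in $M$. Statements about directness and bijectivity can therefore be checked when $M$ is a word.

### 6.1. The filtration

Let $f$ and $e$ be the endpoints belonging to the letters $\mathsf F_i$ and $\mathsf E_{\tau i}$ of $\mathsf X_i$. The basis diagrams of Lemma 3.1 fall into five types.

| Type | $f$ is joined to | $e$ is joined to |
|---|---|---|
| 0 | $Y$ | $Y$ |
| 1 | $Y$ | $M$ |
| 2 | $M$ | $Y$ |
| 3 (only if $i=\tau i$) | $e$ | $f$ |
| 4 | $M$ | $M$ |

For a word $Z$ let $T_Z(N)\subset\overline H(Y,ZN)$ be the span of all composites
$$(\mathrm{id}_Z\otimes g)\circ h,\qquad h\colon Y\to ZY',\quad g\colon Y'\to N,$$
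where $ZY'$ is a word of length $m$.

Suppose that $N$ is a word. Let $h$ pull the strands ending in $Z$ to the left and put dots on them, without crossing the other strands among themselves. Let $g$ be a basis diagram of $\overline H(Y',N)$. The composite is then minimal, so these composites are part of a basis by Lemma 3.1. They also span $T_Z(N)$, as one sees by expanding an arbitrary $h$ in diagrams of this form. Thus $T_Z(N)$ has a basis of diagrams in which all endpoints of $Z$ are joined to $Y$.

Put
$$V_0=T_{\mathsf X_i}(M),\qquad V_1=T_{\mathsf F_i}(\mathsf E_{\tau i}M),\qquad V_2=(\sigma\otimes\mathrm{id})\,T_{\mathsf E_{\tau i}}(\mathsf F_iM).$$
If $i=\tau i$, let $u_r\colon1_\mu\to\mathsf X_i1_\mu$ be the cup with $r$ dots. Let $V_3$ be the span of the $u_r\otimes g$ with $g\in\overline H(Y,M)$. If $i\ne\tau i$, put $V_3=0$. Finally let $V'=V_1+V_2+V_3$.

The equivariant structure $\sigma$ is invertible, so $V_0=(\sigma\otimes\mathrm{id})T_{\theta\mathsf X_i}(M)$. Hence $V_0\subset V_1\cap V_2$. For equivariant $M$ the definitions give
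$$\theta\cdot V_0=V_0,\qquad\theta\cdot V_1=V_2.$$

The space $V_0$ has a basis of type 0, and $V_1/V_0$ has a basis of type 1. Similarly, $V_2/V_0$ has a basis obtained by putting a crossing on top of two strands that did not meet before. These are minimal diagrams of type 2. Lemma 3.1 allows any choice of minimal diagrams, so
$$V'/V_0=V_1/V_0\ \oplus\ V_2/V_0\ \oplus\ V_3.\tag{5}$$
Moreover, the diagrams of type 4 form a basis of $V/V'$.

### 6.2. The bottom layer

We have $V_0=\bigoplus V_{k,l}$, summed over all $k,l$ with $a_k=a_l=i$. In $V_{k,l}$, the point $f$ is joined to the $k$th factor of $Y$ and $e$ to the $l$th.

In the quiver Hecke algebra, let $w_k$ pull the $k$th strand to the left, and let $x$ be the dot on the first strand. In the notation of Lemma 3.2, $V_{k,l}$ has a basis of elements
$$(\mathrm{id}\otimes g)\circ(x^rw_k\boxtimes x^sw_l).$$
The equivariant structures on products of the $\mathsf X_j$ are canonical isomorphisms. So by Lemma 3.2 the involution exchanges $V_{k,l}$ and $V_{l,k}$. On
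$$V_{k,k}\cong\mathbb C[x]w_k\otimes\mathbb C[x]w_k\otimes\overline H(\mathsf X_{\mathbf a\setminus k}1_\lambda,M)$$
it flips the first two factors and acts by $\theta$ on the third.

We have $\deg w_k=-i\cdot(a_1+\dots+a_{k-1})$ and $\deg x=2d_i$. Therefore
$$\operatorname{tr}_q(V_0)=\sum_{k:\,a_k=i}\frac{q^{2\deg w_k}}{1-q_i^4}\,\chi(M)(\mathbf a\setminus k)=(L_i\chi(M))(\mathbf a).\tag{6}$$

### 6.3. The middle layer

The first two summands in (5) are exchanged by $\theta$ and contribute nothing.

Let $i=\tau i$, so that $\mu_i=0$. By (U4) and our choice of sign in $\sigma$, we have $\theta\cdot u_0=u_0$. In $\theta\cdot u_r$, slide the dots through the crossing using (U3). Each correction term contains a bubble, which has positive degree because $\mu_i=0$. Hence
$$\theta\cdot u_r=u_r+\sum_{s<r}u_s\otimes z_s$$
for polynomials $z_s$ in the bubbles of the region $\mu$.

The $z_s$ act on $\overline H(Y,M)$. So $V_3$ is $\theta$-stable, and $\theta$ is triangular on it with respect to $r$. As $\deg u_r=d_i(2r+1)$, we obtain in all cases
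$$\operatorname{tr}_q(V'/V_0)=\delta_{i,\tau i}\frac{q_i}{1-q_i^2}\,\chi(M)(\mathbf a)=-\beta_{i,0}\,\chi(M)(\mathbf a).\tag{7}$$

### 6.4. The top layer

Let $\mathrm{ev}\colon\mathsf X_{\tau i}\mathsf X_i1_\mu=\mathsf F_{\tau i}\mathsf E_i\mathsf F_i\mathsf E_{\tau i}1_\mu\to1_\mu$ consist of two nested caps. Bending $f$ and $e$ down defines a map
$$V\longrightarrow\overline H(\mathsf X_{\tau i}Y,M),\qquad g\longmapsto(\mathrm{ev}\otimes\mathrm{id})\circ(\mathrm{id}\otimes g).$$
It sends the diagrams of type 4 to a basis.

It kills $V_1$ and $V_3$, whose images factor through words of length $m$. It kills $V_2$ for the same reason, once the crossing $\sigma$ has been moved around the two caps. So it induces an isomorphism on $V/V'$.

By (U1), the degree of this isomorphism is
$$\deg\mathrm{ev}=d_i(1-\mu_i-a_{i,\tau i})+d_i(1+\mu_{\tau i})=d_i(2-2\mu_i-a_{i,\tau i}).$$
The diagram $\theta\cdot\mathrm{ev}$ consists of the two caps with a sideways crossing at each end. The two crossings carry the same sign. By isotopy they form the double crossing of (U2), and $\mu_i=0$ if $i=\tau i$. Hence $\theta\cdot\mathrm{ev}=\epsilon_i\,\mathrm{ev}$, and
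$$\operatorname{tr}_q(V/V')=\epsilon_i\,q^{-\deg\mathrm{ev}}\,\chi(M)(\tau i\,\mathbf a)=c_{i,\mu}\,(D_{\tau i}\chi(M))(\mathbf a).\tag{8}$$

Adding (6), (7) and (8) proves Proposition 3.5. ∎
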